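\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assume}[thm]{Assumption}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}

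\title{Exponential convergence rates for random walks\\ and diffusions on Sierpinski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that random walks and reflecting diffusions on the level-$N$ approximations of a
generalized Sierpinski carpet converge to Brownian motion on the carpet exponentially fast
in $N$, that is, at a polynomial rate in the mesh. The estimates cover heat kernels in the
supremum norm, laws of paths, and effective resistances. They hold for every generalized
carpet in every dimension, and allow independent, uniformly elliptic random coefficients.
We give two consequences. The resistances of Barlow and Bass satisfy
$R_N=c\rho^N(1+O(\theta^N))$ with $\theta<1$, and on a planar carpet an anisotropic medium
becomes isotropic exponentially fast. The proof applies the uniqueness theorem for Brownian
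motion on the carpet to a rescaled limit of the error.
\end{abstract}

\tableofcontents

\section{Introduction}

For random walks on $\mathbb Z^d$, the error in the approximation by Brownian motion is
described by the Berry--Esseen theorem, its local versions, and strong approximation. On
fractals such estimates are recent. Oishi \cite{Oi} bounded the difference between the heat
kernels of two measured resistance metric spaces by a power of the distance between the
spaces. This gave a rate for the Sierpinski gasket (see \cite{PS} for resolvents), and it is
conjectured in \cite{Oi} that the results can be adapted to the planar Sierpinski carpet.

The obstacle is that the distance between the spaces is an input. On the gasket it is easy
to bound, because the graph energies are traces of the limiting energy. A carpet is
infinitely ramified, there is no such relation, and the scaling factor is not known in
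closed form. Even convergence took a long time to prove.
\begin{itemize}
\item Barlow and Bass \cite{BB89,BB99} and Kusuoka and Zhou \cite{KZ} constructed
diffusions on carpets by taking subsequential limits. In \cite{BB90} the resistance $R_N$
across the $N$-th approximation was shown to be comparable to $\rho^N$ for some $\rho$, and
it was asked whether $\rho^{-N}R_N$ converges.
\item Barlow, Bass, Kumagai and Teplyaev \cite{BBKT} proved that the limiting diffusion is
unique up to its speed.
\item Cao and Chen \cite{CC} proved that $\rho^{-N}R_N$ and the rescaled reflecting Brownian
motions converge along the full sequence. They note that their method adapts to graphs, and
announce work on random media.
\item Barlow, Hattori, Hattori and Watanabe \cite{BHHW} bounded the large-scale anisotropy
of a planar carpet made of an anisotropic material, and conjectured that it disappears. This
homogenization problem is the subject of a recent preprint of Cao, Chen and Qiu \cite{CCQ}.
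For random media on finitely ramified fractals, see \cite{KK,CJQ}.
\end{itemize}
To our knowledge, no rate of convergence has been obtained on any carpet, even for the
simple random walk. The purpose of this paper is to prove an exponential one. We claim no
priority for the qualitative convergence statements that it contains.

We now describe the setting. Fix integers $d\ge2$ and $L\ge3$, divide $F_0=[0,1]^d$ into
$L^d$ equal closed cubes, and let $F_1\ne F_0$ be the union of $m$ of them. We impose the
standard conditions of \cite{BBKT}.
\begin{itemize}
\item $F_1$ is invariant under the isometries of $F_0$, has connected interior, and contains
$[0,1]\times\{0\}^{d-1}$.
\item If $B\subseteq F_0$ is a cube made of $2^d$ cubes of the grid of mesh $L^{-k}$,
$k\ge1$, then the interior of $F_1\cap B$ is connected or empty.
\end{itemize}
Repeating the pattern gives sets $F_k$, each the union of a family $\cS_k$ of $m^k$ cubes of
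side $L^{-k}$. The \emph{generalized Sierpinski carpet} is $F=\bigcap_kF_k$. Let $\mu$ be
its normalized Hausdorff measure, and let $(\cE,\cF)$, $X$ and $p$ be the Dirichlet form,
the process and the heat kernel of its Brownian motion. We write $\rho$ for the energy
scaling factor and $\tau=m\rho=L^{d_w}$ for the time scaling factor. We consider two
approximations on a set $V_N$ with its uniform probability measure $\mu_N$.
\begin{itemize}
\item[(RW)] $V_N$ is the set of centres of the cubes in $\cS_N$. Two centres form an edge if
their cubes share a face, and
$\cE_N(u)=\rho^N\sum_{e=\{x,y\}}\omega_e(u(x)-u(y))^2$.
\item[(RD)] $V_N=F_N$, and
$\cE_N(u)=(\rho L^{d-2})^N\sum_{S\in\cS_N}\int_S\nabla u\cdot\omega_S\nabla u\,dx$ for
$u\in H^1(F_N^\circ)$, where the $\omega_S$ are symmetric matrices.
\end{itemize}
Let $X^N$ be the associated random walk or reflecting diffusion, and $p_N$ its heat kernel
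with respect to $\mu_N$. Let $\bG$ be the group of signed permutation matrices if $d\ge3$,
and the smaller group of diagonal matrices with entries $\pm1$ if $d=2$.

\begin{assume}\label{as}
The environment $\omega$, with law $\bP$, satisfies the following.
\begin{itemize}
\item[(A1)] Its coordinates are independent, and their values or eigenvalues lie in
$[\Lambda^{-1},\Lambda]$.
\item[(A2)] In (RW), the law of $\omega_e$ depends only on the direction of $e$, and it is
the same for all directions if $d\ge3$. In (RD), the $\omega_S$ have a common law, which is
invariant under conjugation by $\bG$. These laws do not depend on $N$.
\end{itemize}
\end{assume}

This includes the simple random walk and reflecting Brownian motion. We call $x\in F$ and
$x_N\in V_N$ \emph{close} if $|x-x_N|\le\sqrt d\,L^{-N}$. Our main results are as follows.

\begin{thm}\label{mainhk}
Suppose that Assumption \ref{as} holds. There are constants $C,\kappa<\infty$ and
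$\theta\in(0,1)$ depending only on $F$ and $\Lambda$, a deterministic $a\in(0,\infty)$, and
random variables $h_N=h_N(\omega)$ with $\bE h_N\le C\theta^N$, such that the following
hold whenever $x,y\in F$ are close to $x_N,y_N\in V_N$, respectively.
\begin{itemize}
\item[\rm(i)] $|p(at,x,y)-p_N(t,x_N,y_N)|\le(1+t^{-\kappa})h_N$ for all $t>0$.
\item[\rm(ii)] Given $\omega$, the processes started from $x$ and $x_N$ can be coupled so that
\[
P\Big(\sup_{t\le1}|X_{at}-X^N_t|>h_N\Big)\le h_N .
\]
\end{itemize}
\end{thm}

Let $\sigma^{(i)}_N$ be the conductance of $V_N$ in direction $i$. This is the infimum of
$\cE_N(u)$ over continuous $u$ that equal $0$ where the $i$-th coordinate is minimal and $1$
where it is maximal. Let $\sigma$ be the same quantity for $\cE$; by symmetry it does not
depend on $i$.

\begin{thm}\label{mainres}
The variables $h_N$ can be chosen so that the following also hold.
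\begin{itemize}
\item[\rm(i)] $|\sigma^{(i)}_N-a\sigma|\le h_N$ for $1\le i\le d$.
\item[\rm(ii)] For $d=2$ and the model {\rm(RW)}, the resistance metrics of $\cE$ and
$\cE_N$ satisfy $|R(x,y)-aR_N(x_N,y_N)|\le h_N$.
\end{itemize}
\end{thm}

\begin{rmk}
For a deterministic medium, $h_N\le C\theta^N$. In general, the Borel--Cantelli lemma gives
$h_N\le\theta^{N/2}$ for large $N$ almost surely, however the environments of different
levels are coupled. We do not assume that $\cE$ is a resistance form, so the Menger sponge
and carpets of spectral dimension greater than $2$ are included.
\end{rmk}

\begin{rmk}
The constant $\theta$ comes from a compactness argument. We obtain neither a numerical value
for it nor the optimal rate.
\end{rmk}

The proof runs as follows. We pair a local solution for $\cE_N$ with one for $\cE$ in two
ways, once in each energy. The difference is a signed measure. Let $\ep_n$ be its size on a
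box that is $L^n$ times larger than the mesh, after optimizing the relative normalization of
the two energies. Since measures add over boxes, $\ep_{n+j}\le C\ep_n$ with $C$ independent
of $j$. We then divide the error at level $n+j$ by $\ep_n$ and let $j\to\infty$. The limit
is a local bilinear form, bounded by $\cE$ and invariant under the local symmetries. Adding
a small multiple of it to $\cE$ gives an invariant Dirichlet form, so by \cite{BBKT} the
limit is a multiple of $\cE$. That multiple can be absorbed in the normalization. Hence
$\ep_{n+j}\le\ep_n/2$ for a fixed $j$, up to an exponentially small term.

Proving decay by compactness and a classification of limits is a classical strategy; see
\cite{AA} for minimal surfaces and \cite{AL} for periodic homogenization. The control of
fluctuations by a variance inequality is also standard in homogenization \cite{GO}. The new
ingredient is a measure of the error for which this strategy works without coordinates,
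correctors or an explicit limit.

Section \ref{pre} collects known facts and some consequences. Section \ref{rig} puts the
uniqueness theorem in a linear form, and Section \ref{loc}, the core of the paper, proves
the decay of $\ep_n$. Sections \ref{green}--\ref{res} deduce the main theorems, and Section
\ref{ex} gives examples. Appendix \ref{app} proves the planar uniqueness statement needed
for anisotropic media.

We use the following notation.
\begin{itemize}
\item The constants $C,c_0$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$,
depend only on $F$ and $\Lambda$ unless stated otherwise. The same applies to the exponents
$\theta\in(0,1)$ and $b>0$. All of them may change from line to line.
\item We write $\cE(u)=\cE(u,u)$, and similarly for other bilinear maps. For a measure
$\nu$ we write $\nu(\phi)=\int\phi\,d\nu$. The norm $\|\cdot\|_{C^\alpha}$ is the supremum
norm plus the Euclidean $\alpha$-H\"older constant.
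\end{itemize}

\section{Preliminaries}\label{pre}

\subsection{Brownian motion on the carpet}

For $S\in\cS_k$, let $\Psi_S$ be the homothety from $F_0$ onto $S$. Let
$\varphi_S:F\to F\cap S$ be the folding map, which is the identity on $S$ and is extended by
reflection in the hyperplanes of the level-$k$ grid.

The form $(\cE,\cF)$ is regular, strongly local and conservative, and $\tau\ge L^2$
\cite{BB99,BBKT}. Put $\cC=\cF\cap C(F)$, and let $\Gamma(u,v)$ be the energy measure,
normalized to have total mass $\cE(u,v)$. We use the product and chain rules for energy
measures, and the fact that $\Gamma(u)$ does not charge the level sets of $u$
\cite{BH,FOT}.

\begin{prp}\label{known}\quad
\begin{itemize}
\item[\rm(i)] $\cE$ is invariant under the isometries of $F_0$. A function $u\in C(F)$ lies
in $\cC$ if and only if $u\circ\Psi_S\in\cC$ for all $S\in\cS_1$.
\item[\rm(ii)] Let $u\in\cF$ and $S\in\cS_k$. Then $u\circ\Psi_S$ and $u\circ\varphi_S$ lie
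in $\cF$, $\Gamma(u)(\partial S)=0$, and
$\Gamma(u)(\Psi_S(B))=\rho^k\Gamma(u\circ\Psi_S)(B)$ for Borel sets $B\subseteq F$.
\item[\rm(iii)] Let $\cQ$ be a local, regular, conservative Dirichlet form with domain
$\cF$, and put $\cQ^S(u)=m^{-k}\cQ(u\circ\varphi_S)$ for $S\in\cS_k$. Suppose that
$\cQ=\sum_{S\in\cS_k}\cQ^S$ for every $k$, and that $\cQ^S(u)=\cQ^{S'}(u')$ whenever
$u=u'\circ\Phi$ on $S$ for an isometry $\Phi$ from $S$ onto $S'$. Then $\cQ$ is a multiple
of $\cE$.
\end{itemize}
\end{prp}

For (i) and (ii), see \cite[Proposition 4.15 and Section 5]{Hi}, and also \cite{Ka} and the
appendices of \cite{CC}. Part (iii) is \cite[Theorem 1.2 and Definition 2.15]{BBKT}.

\subsection{Uniform regularity}

We allow $N=\infty$, with $V_\infty=F_\infty=F$, $\cE_\infty=\cE$ and $L^{-\infty}=0$. Let
$\cC_N$ be the set of continuous functions in the domain of $\cE_N$, let $\Delta_N$ be the
generator, and let $\Gamma_N$ be the energy measure. In (RW), $\Gamma_N$ puts the energy of
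each edge at its midpoint. If functions on the graph are extended linearly along edges, then
in all cases
\begin{equation}\label{leib}
\cE_N(u,\chi w)=\int\chi\,d\Gamma_N(u,w)+\int w\,d\Gamma_N(u,\chi).
\end{equation}
The statements of this section hold for every $\omega$ satisfying the bounds in (A1).

\begin{prp}\label{unif}
There are $\alpha\in(0,1)$ and $\kappa,C_0\ge1$ such that the following hold for
$N\le\infty$, $x\in F_N$, $y\in V_N$, $r\ge L^{-N}$ and $t>0$.
\begin{itemize}
\item[\rm(i)] $\inf_{c\in\R}\int_{B(x,r)}|u-c|^2d\mu_N\lesssim r^{d_w}\Gamma_N(u)(B(x,C_0r))$
for $u$ in the domain of $\cE_N$.
\item[\rm(ii)] If $u$ is weakly harmonic in $B(x,C_0r)$, then
$\|u\|_{C^\alpha(B(x,r))}\le C(r)\|u\|_{L^2(B(x,C_0r),\mu_N)}$.
\item[\rm(iii)] $\|p_N(t,y,\cdot)\|_{C^\alpha}\lesssim1+t^{-\kappa}$.
\item[\rm(iv)] $P_y(\sup_{s\le t}|X^N_s-y|\ge r)\lesssim
\exp(-c_0r(t\vee\tau^{-N})^{-1/d_w})$.
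\end{itemize}
\end{prp}

These are standard consequences of the two-sided heat kernel estimates and the parabolic
Harnack inequality. The latter are proved on the unbounded carpet, pre-carpet and graph in
\cite{BB99,BBg}. They are stable under bounded changes of the coefficients, with constants
depending only on $\Lambda$ \cite{BB04,BBK}. To pass to $V_N$, extend $\omega$ from $L^NV_N$
to the unbounded set by reflection, giving conductance $1$ to edges that cross a mirror.
Folding then maps the unbounded process to a rescaling of $X^N$.

Let $G_N$ be the inverse of $-\Delta_N$ on functions of mean zero, with $G_N1=0$, and write
$G=G_\infty$. For $t\le1$, the increment of $P^N_tf$ between $x$ and $y$ is at most
$C\|f\|_\infty(1\wedge t^{-\kappa}|x-y|^\alpha)$. We integrate in $t$, using the spectral
gap given by (i) for $t>1$. After decreasing $\alpha$, this gives
\begin{equation}\label{hold}
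\|G_Nf\|_{C^\alpha}+\cE_N(G_Nf)^{1/2}\lesssim\|f\|_\infty .
\end{equation}
By (iv),
\begin{equation}\label{smooth}
\|u-(1-s\Delta_N)^{-1}u\|_\infty\lesssim s^{\alpha/d_w}\|u\|_{C^\alpha},\qquad s\ge\tau^{-N}.
\end{equation}
If $d=2$, then $\rho\ge L^2/m>1$. Summing (i) over scales then shows, for $N=\infty$ and in
(RW), that every function of finite energy is continuous, with
\begin{equation}\label{morrey}
|u(x)-u(y)|^2\lesssim|x-y|^{\log\rho/\log L}\cE_N(u).
\end{equation}

\subsection{Local solutions}

A \emph{vertex of level $k$} is a corner $z$ of a cube in $\cS_k$. Its \emph{star} is the
open box $U_z=z+L^{-k}(-1,1)^d$, and $sU_z$ denotes the concentric box scaled by $s$. A
\emph{block of level $k$} is such a star or the interior $S^\circ$ of a cube $S\in\cS_k$. We
also regard $\R^d$ as a block of level $0$. For a block $U$ of level $k<N$, let $\cC_N(U)$
consist of the continuous functions $u$ on
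$V_N\cap\bigcup\{S\in\cS_k:S\subseteq\overline U\}$ with $u\circ\Psi_S\in\cC_{N-k}$ for
each of these $S$. Their energy measures are defined on $U$.

\begin{dfn}
We write $u\in\cD_N(U)$ if $u\in\cC_N(U)$ and there is a bounded function $f$, called a
\emph{source} of $u$, such that $\Gamma_N(u,w)(U)=\int fw\,d\mu_N$ for all $w\in\cC_N$ with
$\dist(\supp w,U^c)>L^{-N}$. Taking a source of minimal norm, we set
\[
\|u\|_U^2=\Gamma_N(u)(U)+(m\tau)^{-k}\|f\|_\infty^2 .
\]
\end{dfn}

The weight is chosen so that both terms are multiplied by $\rho^j$ when the block, the
function and the environment are shrunk by the factor $L^{-j}$.

\begin{lem}\label{reg}\quad
\begin{itemize}
\item[\rm(i)] Let $A$ be compact and $O$ open, with $r=\dist(A,O^c)/4>0$. For $N$ large
depending on $r$, there is $\chi\in\cC_N$ with values in $[0,1]$ and
$\cE_N(\chi)+\|\chi\|_{C^\alpha}\le C(r)$, which equals $1$ within distance $r$ of $A$ and
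$0$ within distance $r$ of $O^c$. We call it a cutoff for $(A,O)$.
\item[\rm(ii)] Let $U$ be a star of level $k$ and $s<1$. For $N$ large depending on $k$ and
$s$, every $u\in\cD_N(U)$ satisfies $\inf_c\|u-c\|_{C^\alpha(sU)}\le C(k,s)\|u\|_U$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $B$ be the $2r$-neighbourhood of $A$, and take $\chi=0\vee((3P^N_t1_B-1)\wedge1)$
with $t=t(r)$ small. Then $\cE_N(\chi)\lesssim t^{-1}$, and the other properties follow from
Proposition \ref{unif}(iii) and (iv).

(ii) Apply Proposition \ref{unif}(i) to $u\circ\Psi_S$ for each cube $S$ of the star, and to
$u$ on a small ball about its centre. That ball contains a fixed proportion of the mass of
each $S$. Hence $\|u-c\|_{L^2(U)}\le C(k)\|u\|_U$ for some $c$. Now cover $sU\cap V_N$ by
balls $B(x,r)$ with $r=r(k,s)$ small. Extend the source from $B(x,2C_0r)$ to a function
$\tilde f$ of mean zero, without increasing its supremum norm. Then $u-c-G_N\tilde f$ is
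harmonic in $B(x,C_0r)$, and we conclude by Proposition \ref{unif}(ii) and \eqref{hold}.
\end{proof}

\subsection{Passing between the two spaces}\label{transfer}

By regularity there is a function in $\cC$, with values in $[0,1]$, which is $0$ on
$\{x_1=0\}$ and $1$ on $\{x_1=1\}$. Symmetrizing it and permuting coordinates, we obtain a
map $H:F\to F_0$ with components in $\cC$ that commutes with the isometries of $F_0$ and
sends each face into itself. Define $H_N=\Psi_S\circ H\circ\Psi_S^{-1}$ on $F\cap S$ for
$S\in\cS_N$. These definitions agree on overlaps, because $H$ preserves faces and commutes
with coordinate reflections.

For a vertex $z$ of level $N<\infty$, put $\lambda_z(x)=\prod_i(1-L^N|x_i-z_i|)^+$. Let
$M_z$ denote the average over $U_z$, with respect to $\mu$ or $\mu_N$. For $v$ on $F$ and $u$
on $V_N$, define
\[
\pi v=\sum_zM_z(v)\lambda_z|_{V_N}\in\cC_N,\qquad
\iota u=\sum_zM_z(u)\,\lambda_z\circ H_N\in\cC .
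\]
These operators preserve constants and have range $O(L^{-N})$, so they can be applied to
functions on a block away from its boundary. There they commute with the similarities between
blocks that preserve the cell structure.

Both $\lambda_z$ and $\lambda_z\circ H_N$ have energy $O(\rho^N)$. By Proposition
\ref{unif}(i), the squared difference of neighbouring averages is at most $C\rho^{-N}$ times
the energy in a ball of radius $CL^{-N}$. So, if $B^*$ is the $CL^{-N}$-neighbourhood of $B$,
\begin{equation}\label{bdd}
\Gamma_N(\pi v)(B)\lesssim\Gamma(v)(B^*),\qquad
\Gamma(\iota u)(B)\lesssim\Gamma_N(u)(B^*).
\end{equation}
Finally, for $f$ on $F$, let $Jf$ be the function on $V_N$ which on each $S\in\cS_N$ equals
the $\mu$-average of $f$ over $S$. The operator $J$ and its adjoint $J^*$ are contractions
on $L^2$ and $L^\infty$. We write
\[
u^f_N=G_NJf,\qquad u^f_\infty=Gf .
\]

\begin{lem}\label{ident}
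If $\|f\|_\infty,\|g\|_\infty\le1$, then
\begin{align}
\cE_N(u^f_N,\pi Gg)&=\la f,Gg\ra+O(L^{-\alpha N}),\label{id1}\\
\cE(\iota u^f_N,Gg)&=\la Jf,G_NJg\ra+O(L^{-\alpha N}).\label{id2}
\end{align}
Moreover, $\cE_N(u^f_N)\lesssim\cE(Gf)+L^{-\alpha N}$ and
$\cE(Gf)\lesssim\cE_N(u^f_N)+L^{-\alpha N}$.
\end{lem}

\begin{proof}
We may assume that $f$ and $g$ have mean zero. The left sides are then $\la f,J^*\pi Gg\ra$
and $\la\iota u^f_N,g\ra$. By \eqref{hold}, both $J^*\pi Gg-Gg$ and $\iota u^f_N-J^*u^f_N$
are uniformly $O(L^{-\alpha N})$. For the last claim, take $g=f$ and use \eqref{bdd} and the
Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}\label{dom}
Let $U$ be a block, and let $A\subseteq O\Subset U$ with $A$ compact and $O$ open. For large
$N$, all $u\in\cD_N(U)$ and $v\in\cC_\infty(U)$ satisfy
\[
\Gamma_N(u)(A)\le C\,\Gamma(v)(O)+C(A,O,U)\,\|u\|_U\sup_{O\cap V_N}|u-\pi v| .
\]
\end{lem}

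\begin{proof}
Let $\chi$ be a cutoff for $(A,O)$, and test the equation of $u$ with $\chi(u-\pi v)$. By
\eqref{leib}, $\int\chi\,d\Gamma_N(u,u-\pi v)$ is bounded by the last term. Now use
$2\Gamma_N(u,\pi v)\le\Gamma_N(u)+\Gamma_N(\pi v)$ and \eqref{bdd}.
\end{proof}

\section{Rigidity of invariant forms}\label{rig}

In this section we put the uniqueness theorem in a form that does not require positivity.

\begin{thm}\label{rigid}
Let $\cD\subseteq\cC$ be a subspace that is dense in $\cF$ modulo constants. Let $\Theta$ be
a bilinear map from $\cD\times\cD$ to the finite signed measures on $F_0$. Suppose that for
some $M<\infty$ the following hold for all $u,v,u',v'\in\cD$ and all Lipschitz $\phi$.
\begin{itemize}
\item[\rm(R1)] $|\Theta(u,v)(\phi)|\le M\|\phi\|_\infty
\Gamma(u)(\supp\phi)^{1/2}\,\Gamma(v)(\supp\phi)^{1/2}$.
\item[\rm(R2)] If $S,S'\in\cS_k$, $\Phi:S\to S'$ is an isometry with linear part in $\bG$,
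and $\supp\phi\subseteq S^\circ$, then
\begin{multline*}
|\Theta(u,v)(\phi)-\Theta(u',v')(\phi\circ\Phi^{-1})|\\
\le M\|\phi\|_\infty\big\{\Gamma(u-u'\circ\Phi)(S^\circ)^{1/2}\cE(v)^{1/2}
+\cE(u')^{1/2}\Gamma(v-v'\circ\Phi)(S^\circ)^{1/2}\big\}.
\end{multline*}
\item[\rm(R3)] $\Theta(u,v)(1)=\Theta(v,u)(1)$.
\end{itemize}
Then $\Theta=\lambda\Gamma$ for some $\lambda\in\R$.
\end{thm}

\begin{proof}
By (R1), first for open sets $B$ and then for Borel sets by outer regularity,
\begin{equation}\label{T1}
|\Theta(u,v)|(B)\le M\,\Gamma(u)(B)^{1/2}\Gamma(v)(B)^{1/2}.
\end{equation}
Thus $\Theta$ extends continuously to $\cF\times\cF$, and the extension satisfies
\eqref{T1}, (R2) and (R3). It does not charge the boundaries of cubes. Therefore (R2) gives
\begin{equation}\label{T2}
\Theta(u,v)(S)=\Theta(u',v')(S')\quad
\text{if $u=u'\circ\Phi$ and $v=v'\circ\Phi$ on $S$.}
\end{equation}
On each cube of $\cS_k$, the folding map $\varphi_S$ is an isometry with linear part in
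$\bG$. Hence
\begin{equation}\label{T3}
\Theta(u\circ\varphi_S,v\circ\varphi_S)(1)=m^k\,\Theta(u,v)(S),\qquad S\in\cS_k .
\end{equation}

Let $\mathfrak Q$ be the set of symmetric forms $\cQ$ on $\cF$ which are bounded below by a
positive multiple of $\cE$ and are the total mass of a bilinear map satisfying \eqref{T1},
for some $M$, and \eqref{T2}. Such a form is comparable to $\cE$, so it is closed and
regular. By \eqref{T1}, $\cQ(u,v)=0$ whenever $\Gamma(u)$ and $\Gamma(v)$ are mutually
singular. This gives strong locality and $\cQ(1)=0$. It also gives the Markov property.
Indeed, for $\bar u=0\vee(u\wedge1)$, the measure $\Gamma(\bar u)$ is carried by $\{0<u<1\}$
and $\Gamma(u-\bar u)$ by its complement, so $\cQ(u)=\cQ(\bar u)+\cQ(u-\bar u)$.

If $d\ge3$, then \eqref{T2}, \eqref{T3} and Proposition \ref{known}(iii) show that every
element of $\mathfrak Q$ is a multiple of $\cE$. If $d=2$, this is Proposition \ref{planar}.
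The total mass of $\Theta+(M+1)\Gamma$ lies in $\mathfrak Q$, so
$\Theta(\cdot,\cdot)(1)=\lambda\cE$ for some $\lambda$. By \eqref{T3}, the measures
$\Theta(u,v)$ and $\lambda\Gamma(u,v)$ agree on all cubes, and so they are equal.
\end{proof}

\section{Estimates for local errors}\label{loc}

We first define the quantity to be iterated. For $c\in\R$, $u$ on $V_N$ and $v$ on $F$,
consider the signed measure
\[
\nu^c_N(u,v)=\Gamma_N(u,\pi v)-c\,\Gamma(\iota u,v).
\]
By \eqref{bdd} there is $n_0$ with the following property. If $U$ is a star of level $k$,
$N\ge k+n_0$, $u\in\cD_N(U)$ and $v\in\cD_\infty(U)$, then $\nu^c_N(u,v)$ is defined on
$\frac34U$, where its total variation is at most $C(1+|c|)\|u\|_U\|v\|_U$. For Lipschitz
$\phi$ vanishing off $\frac23U$, put $\|\phi\|_k=\|\phi\|_\infty+L^{-k}\Lip(\phi)$ and
\[
\xi^c_N(U,v,\phi)=\sup\big\{|\nu^c_N(u,v)(\phi)|:u\in\cD_N(U),\ \|u\|_U\le1\big\}.
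\]
This is a universally measurable function of $\omega$, since the sets $\{\xi^c_N>s\}$ are
projections of Borel subsets of a Polish space. For $n\ge n_0$, define
\[
\ep_n(c)=\sup\|\xi^c_{k+n}(U,v,\phi)\|_{L^2(\bP)} .
\]
The supremum is over $k\ge0$, stars $U$ of level $k$, and deterministic $v$ and $\phi$ as
above with $\|v\|_U\le1$ and $\|\phi\|_k\le1$. Note that
\begin{equation}\label{lip}
\ep_n(0)\lesssim1,\qquad|\ep_n(c)-\ep_n(c')|\lesssim|c-c'| .
\end{equation}
The main result of this section is the following.

\begin{thm}\label{decay}
There is a deterministic $a\asymp1$ such that $\ep_n(a)\lesssim\theta^n$ for all $n\ge n_0$.
\end{thm}

The \emph{shape} of a star records which of its $2^d$ cubes belong to $\cS_k$. There are
finitely many shapes. Since corner cubes are retained, a vertex of level $k$ has the same
shape at all higher levels. Hence all shapes that occur do so at one level $k_0$. Stars of
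the same shape are related by a homothety, which preserves the law of the environment. By
scaling, \emph{the supremum defining $\ep_n(c)$ may be restricted to $k=k_0$}.

For a set $A$, let $A^{(k)}$ be its closed $2L^{-k}$-neighbourhood in the maximum norm. For
a local solution $u$ with source $f$, put
\[
[u]^2_{k,A}=\Gamma_N(u)(A^{(k)})+\tau^{-k}\|f\|^2_\infty .
\]
The first lemma says that local errors can be summed without loss.

\begin{lem}\label{patch}
Let $N=k+n$ with $n\ge n_0$. Let $U$ be a block of level at most $k$, let
$A^{(k)}\subseteq U$, and let $\phi$ be Lipschitz and vanish off $A$. For each
$v\in\cD_\infty(U)$ there is a random variable $\Xi$ such that
\[
|\nu^c_N(u,v)(\phi)|\le\Xi\,[u]_{k,A}\ \text{ for all }u\in\cD_N(U),\qquad
\|\Xi\|_{L^2(\bP)}\lesssim\ep_n(c)\|\phi\|_k[v]_{k,A}.
\]
\end{lem}

\begin{proof}
Take a partition of unity $(\psi_z)$ on $F_k$, indexed by the vertices of level $k$, such
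that $\psi_z$ vanishes off $\frac23U_z$ and $\|\psi_z\|_k\lesssim1$. In the sums below, $z$
ranges over the vertices for which $U_z$ meets $A$. We have
\[
|\nu^c_N(u,v)(\phi)|\le\sum_z\xi_z\|u\|_{U_z},\qquad\xi_z=\xi^c_N(U_z,v,\phi\psi_z).
\]
The stars have bounded overlap, and there are at most $2^dm^k$ of them. Hence
$\sum_z\|u\|^2_{U_z}\lesssim[u]^2_{k,A}$, and likewise for $v$. Also
$\bE\xi_z^2\lesssim\ep_n(c)^2\|\phi\|_k^2\|v\|^2_{U_z}$. We may therefore take
$\Xi=C(\sum_z\xi_z^2)^{1/2}$.
\end{proof}

Applying the lemma in a star of level $k-j$ gives
\begin{equation}\label{mono}
\ep_{n+j}(c)\lesssim\ep_n(c),\qquad j\ge2 .
\end{equation}
Applying it with $U=\R^d$, $k=0$ and $\phi=1$ gives
\begin{equation}\label{glob}
\|\nu^c_N(u^f_N,Gg)(1)\|_{L^2(\bP)}\lesssim\ep_N(c)\|f\|_\infty\|g\|_\infty .
\end{equation}
Fix a non-constant $f\in C(F)$. After enlarging $n_0$, Lemma \ref{ident} shows that
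$\cE(\iota u^f_N,Gf)\asymp1$ for $N\ge n_0$. Comparing \eqref{glob} for two values of $c$,
with $g=f$, we obtain
\begin{equation}\label{nondeg}
|c-c'|\lesssim\ep_n(c)+\ep_n(c').
\end{equation}

The next two lemmas reduce $\ep_n(c)$ to finitely many tests.

\begin{lem}\label{approx}
For every $\eta>0$ there are a finite set $\cA\subseteq C(F)$ and $N_0$, independent of
$\omega$, with the following property. If $N_0\le N\le\infty$, $U$ is a star of level $k_0$,
and $u\in\cD_N(U)$ has $\|u\|_U\le1$, then $\Gamma_N(u-u^f_N)(\frac34U)\le\eta^2$ for some
$f\in\cA$.
\end{lem}

\begin{proof}
Subtract a constant from $u$ and multiply by a cutoff. By Lemma \ref{reg} we obtain
$\tilde u\in\cC_N$ with $\|\tilde u\|_{C^\alpha}+\cE_N(\tilde u)\lesssim1$ such that
$\tilde u-u$ is constant on $\frac9{10}U$. For small $s>0$, let
\[
u_s=(1-s\Delta_N)^{-1}\tilde u,\qquad w=\tilde u-u_s .
\]
Then $-\Delta_Nu_s=w/s$ and $\cE_N(w)\le\cE_N(\tilde u)$. By \eqref{smooth},
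$\|w\|_\infty\lesssim s^{\alpha/d_w}$ for large $N$. Let $\chi$ be a cutoff for
$(\frac34\overline U,\frac45U)$, and let $f_0$ be the source of $u$. By \eqref{leib},
\[
\int\chi\,d\Gamma_N(w)=\int(f_0-w/s)\chi w\,d\mu_N-\int w\,d\Gamma_N(w,\chi)
\lesssim\|w\|_\infty ,
\]
where we dropped the non-positive term $-\chi w^2/s$. Fix $s$ so that
$\Gamma_N(w)(\frac34U)\le\eta^2/4$.

Up to a constant, $u_s=G_N(w/s)$. So \eqref{hold} gives $\|w/s\|_{C^\alpha}\le C(s)$. Extend
$w/s$ to $F_0$ with the same bound, and let $f_1$ be the restriction of the extension to
$F$. Then $\|w/s-Jf_1\|_\infty\le C(s)L^{-\alpha N}$, and $f_1$ lies in a compact subset of
$C(F)$ that depends only on $s$. By \eqref{hold}, a sufficiently fine finite net of this set
can be taken as $\cA$.
\end{proof}

\begin{lem}\label{finite}
For every $\eta>0$ there are $j_0$ and a finite set $\mathcal T$ of triples $(f,g,\phi)$,
with $f,g\in C(F)$ and $\phi$ Lipschitz, such that for $j\ge j_0$, $n\ge n_0$, $c\in\R$ and
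$N=k_0+j+n$,
\[
\ep_{n+j}(c)\le C\eta\,\ep_n(c)
+\sum_{(f,g,\phi)\in\mathcal T}\|\nu^c_N(u^f_N,Gg)(\phi)\|_{L^2(\bP)} .
\]
Here $j_0$ and $\mathcal T$ depend only on $\eta$, $F$ and $\Lambda$.
\end{lem}

\begin{proof}
Let $U,v,\phi$ be as in the definition of $\ep_{n+j}(c)$, with $U$ of level $k_0$. Put
$k=k_0+j$ and $A=\frac23\overline U$. The admissible functions $\phi$ form a compact set in
the supremum norm. So there is an admissible $\phi_0$, in a fixed finite set, with
$\|\phi-\phi_0\|_k\le\eta+2L^{-j}$. Lemma \ref{approx} provides $g\in\cA$ for $v$, and
$f\in\cA$ for each $u\in\cD_N(U)$ with $\|u\|_U\le1$. The sources of $v-Gg$ and $u-u^f_N$
are bounded in terms of $\eta$. Hence, for large $j$,
\[
\|\phi-\phi_0\|_k+[v-Gg]_{k,A}+[u-u^f_N]_{k,A}\lesssim\eta,\qquad
[u]_{k,A}+[v]_{k,A}+[Gg]_{k,A}\lesssim1 ,
\]
where we assume $\eta\le1$. Writing $\nu=\nu^c_N$, we have
\begin{align*}
\nu(u,v)(\phi)={}&\nu(u,v)(\phi-\phi_0)+\nu(u,v-Gg)(\phi_0)\\
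&+\nu(u-u^f_N,Gg)(\phi_0)+\nu(u^f_N,Gg)(\phi_0).
\end{align*}
The functions $g$ and $\phi_0$ are deterministic. By Lemma \ref{patch}, the first three
terms are bounded, uniformly in $u$, by a random variable of $L^2(\bP)$-norm at most
$C\eta\,\ep_n(c)$. We bound the last term by the sum of its absolute values over all choices
of $(f,g,\phi_0)$.
\end{proof}

Each of these tests is close to its mean.

\begin{lem}\label{var}
If $\|f\|_\infty,\|g\|_\infty,\|\phi\|_\infty\le1$, then
$\Var\,\nu^c_N(u^f_N,Gg)(\phi)\lesssim(1+|c|)^2L^{-\alpha N}$.
\end{lem}

\begin{proof}
Index the coordinates of $\omega$ by \emph{sites} $e$, which are midpoints of edges in (RW)
and open cubes in (RD). Let $u=u^f_N$. By \eqref{hold}, the values of $u$ on the edge or cube
$e$ lie in an interval $[s,s']$ with $s'-s\lesssim L^{-\alpha N}$. Test the equation of $u$
with $w=s\vee(u\wedge s')$. This gives, for every $\omega$,
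\begin{equation}\label{atom}
\Gamma_N(u)(e)\le\cE_N(u,w)\lesssim L^{-\alpha N}.
\end{equation}

By \eqref{bdd}, the functional $\ell(w)=\nu^c_N(w,Gg)(\phi)$ equals $\cE_N(w,q)$ for some
$q$ with $\cE_N(q)\lesssim(1+|c|)^2$. Let primes denote the objects obtained by changing
$\omega_e$. Since $\cE'_N(u',q)=\cE_N(u,q)$,
\[
\ell'(u')-\ell(u)=(\ell'-\ell)(u')+(\cE_N-\cE'_N)(u',q).
\]
Both terms involve only the site $e$. By \eqref{atom} for $u'$,
\[
|\ell'(u')-\ell(u)|^2\lesssim L^{-\alpha N}\big(\Gamma_N(\pi Gg)(e)+\Gamma_N(q)(e)\big).
\]
We sum over $e$ and apply the Efron--Stein inequality \cite[Theorem 3.1]{BLM}.
\end{proof}

We now identify subsequential limits. For $\Phi:S\to S'$ as in (R2), Assumption \ref{as}
allows us to couple two environments $\omega$ and $\omega'$, each of law $\bP$, so that the
restriction of $\omega$ to $S^\circ$ is the pull-back under $\Phi$ of the restriction of
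$\omega'$ to $(S')^\circ$. Let $\hat u^{f}_N$ be the function $u^f_N$ of the environment
$\omega'$, composed with $\Phi$. It lies in the space $\cD_N(S^\circ)$ of the environment
$\omega$.

\begin{lem}\label{qual}
Consider a sequence of levels $N\to\infty$, each with a law satisfying Assumption \ref{as}
for the same $\Lambda$. There are a subsequence and $a_*>0$ such that, with
$\bar G=a_*^{-1}G$, the following hold for all $f,f'\in C(F)$.
\begin{itemize}
\item[\rm(i)] $\bE\,\iota u^f_N\to\bar Gf$ weakly in $\cF$.
\item[\rm(ii)] If $k=k(N)\to\infty$ and $A$ is compact, then
$\limsup\bE[u^f_N]^2_{k,A}\lesssim\Gamma(\bar Gf)(A)$. If $A\subseteq S^\circ$, then also
\[
\limsup\bE[u^f_N-\hat u^{f'}_N]^2_{k,A}\lesssim\Gamma(\bar Gf-(\bar Gf')\circ\Phi)(A).
\]
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{hold}, the Arzel\`a--Ascoli theorem and a diagonal argument, there is a
subsequence along which $\bE\,\iota u^f_N$ converges uniformly for every $f\in C(F)$. For
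now, \emph{define} $\bar Gf$ as the limit. It has mean zero. The energies are bounded by
\eqref{bdd}, so $\bar Gf\in\cC$ and (i) holds.

Take the difference of the cases $c=0$ and $c=1$ of Lemma \ref{var}, with $\phi=1$. It shows
that the variance of the average of $\iota u^f_N$ over any fixed cube tends to zero.
Together with \eqref{hold}, this gives $\bE\|u^f_N-\pi\bar Gf\|_\infty\to0$. Now apply Lemma
\ref{dom}, in the block $\R^d$ or $S^\circ$, to a compact neighbourhood of $A$, and let $O$
shrink to $A$. This proves (ii).

It remains to identify $\bar G$. Lemma \ref{ident} gives
\[
\cE(\bar Gf)\lesssim\cE(Gf)\lesssim\cE(\bar Gf,Gf).
\]
The space $G(C(F))$ is dense in the Hilbert space $(\cF/\R,\cE)$. So the map
$Gf\mapsto\bar Gf$ extends to a bounded coercive operator, which is invertible. In
particular, $\cD=\bar G(C(F))$ is dense, and $\bar Gf=0$ only for constant $f$.

Along a further subsequence, the measures $\bE\,\Gamma_N(u^f_N,u^g_N)$ converge weakly for
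all $f,g\in C(F)$. Call the limit $\Theta(\bar Gf,\bar Gg)$. It is symmetric, and (R1)
follows from (ii) and the Cauchy--Schwarz inequality. The difference in (R2) is the limit of
\[
\bE\,\Gamma_N(u^f_N-\hat u^{f'}_N,u^g_N)(\phi)
+\bE\,\Gamma_N(\hat u^{f'}_N,u^g_N-\hat u^{g'}_N)(\phi),
\]
so (R2) follows in the same way. By Theorem \ref{rigid}, $\Theta=a_*\Gamma$ for some $a_*$.
Taking total masses gives $\cE(Gf,\bar Gg)=a_*\cE(\bar Gf,\bar Gg)$. Hence $a_*>0$, and
$Gf=a_*\bar Gf$ by density.
\end{proof}

We can now prove the main result of this section, by a second application of Theorem
\ref{rigid}.

\begin{proof}[Proof of Theorem \ref{decay}]
By \eqref{lip} and \eqref{nondeg}, the function $\ep_n$ attains its minimum $\bar\ep_n$ at
some $c_n$, and $|c_n|\lesssim1$. We claim that there is $j\ge1$, depending only on $F$ and
$\Lambda$, such that
\begin{equation}\label{contr}
\bar\ep_{n+j}\le\tfrac12\big(\bar\ep_n+L^{-\alpha n/2}\big),\qquad n\ge n_0 .
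\end{equation}
Suppose not. Then for each $j$ there are a law and an integer $n=n(j)$ for which
\eqref{contr} fails. Put
\[
k=k_0+j,\qquad N=k+n,\qquad c=c_n,\qquad\beta=\bar\ep_n+L^{-\alpha n/2}.
\]
We let $j\to\infty$ along a subsequence given by Lemma \ref{qual}. Note that
\begin{equation}\label{small}
\ep_n(c)\le\beta,\qquad L^{-\alpha N/2}/\beta\to0 .
\end{equation}

\emph{Step 1: the rescaled error has a limit.} For $f,g\in C(F)$ and Lipschitz $\phi$, set
\[
\Theta_j(f,g,\phi)=\beta^{-1}\bE\,\nu^c_N(u^f_N,Gg)(\phi).
\]
With $A=\supp\phi$, Lemma \ref{patch} gives
\begin{equation}\label{key}
|\Theta_j(f,g,\phi)|\lesssim\|\phi\|_k\big(\bE[u^f_N]^2_{k,A}\big)^{1/2}[Gg]_{k,A}
\lesssim\|\phi\|_k\|f\|_\infty\|g\|_\infty .
\end{equation}
Pass to a subsequence along which $\Theta_j$ converges for $f$, $g$ and $\phi$ in countable
uniformly dense sets. Since $\|\phi\|_k\to\|\phi\|_\infty$, it then converges for all $f,g$
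and all Lipschitz $\phi$. The limit is bounded by a multiple of $\|\phi\|_\infty$. So it is
the integral of $\phi$ against a signed measure, which we denote by $\Theta(Gf,Gg)$.

\emph{Step 2: the limit is a multiple of $\Gamma$.} We check the hypotheses of Theorem
\ref{rigid} with $\cD=G(C(F))$. Condition (R1) follows from \eqref{key} and Lemma
\ref{qual}(ii), since $[Gg]^2_{k,A}\to\Gamma(Gg)(A)$. As $\pi$ and $\iota$ commute with
$\Phi$ near $\supp\phi$, the difference in (R2) is the limit of
\[
\beta^{-1}\bE\,\nu^c_N(u^f_N-\hat u^{f'}_N,Gg)(\phi)
+\beta^{-1}\bE\,\nu^c_N(\hat u^{f'}_N,Gg-(Gg')\circ\Phi)(\phi).
\]
So (R2) follows from Lemma \ref{patch} in the block $S^\circ$ and Lemma \ref{qual}(ii). The
main terms in \eqref{id1} and \eqref{id2} are symmetric in $f$ and $g$, so \eqref{small}
gives (R3). Hence $\Theta=\lambda\Gamma$ for some $\lambda\in\R$.

\emph{Step 3: changing the normalization.} Put $c'=c+\lambda a_*\beta$. By Lemma
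\ref{qual}(i),
\[
\beta^{-1}\bE\,\nu^{c'}_N(u^f_N,Gg)(\phi)
=\Theta_j(f,g,\phi)-\lambda a_*\Gamma(\bE\,\iota u^f_N,Gg)(\phi)\to0 .
\]
Lemma \ref{var} and \eqref{small} then give
$\|\nu^{c'}_N(u^f_N,Gg)(\phi)\|_{L^2(\bP)}=o(\beta)$ for every fixed triple $(f,g,\phi)$. By
\eqref{lip}, $\ep_n(c')\lesssim(1+|\lambda|a_*)\beta$. Lemma \ref{finite} therefore yields
\[
\tfrac12\le\limsup_{j\to\infty}\beta^{-1}\ep_{n+j}(c')\le C(1+|\lambda|a_*)\eta
\]
for every $\eta>0$. This is a contradiction, and \eqref{contr} is proved.

Iterating \eqref{contr} gives $\bar\ep_n\lesssim\theta^n$. By \eqref{mono} and
\eqref{nondeg}, $|c_n-c_{n'}|\lesssim\theta^n$ for $n'\ge n+2$. So $c_n$ converges to a limit
$a$, and $\ep_n(a)\lesssim\theta^n$ by \eqref{lip}. Finally, for the non-constant $f$ fixed
above, \eqref{id1} and \eqref{glob} give $a\,\bE\,\cE(\iota u^f_N,Gf)\to\la f,Gf\ra$. Hence
$a\asymp1$.
\end{proof}

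\section{Estimates for Green operators}\label{green}

This section turns Theorem \ref{decay} into a bound in operator norm. Set
\[
\delta_N=\|JG-aG_NJ\|_{L^2(\mu)\to L^2(\mu_N)}+L^{-N}.
\]

\begin{thm}\label{op}
We have $\delta_N\lesssim1$ and $\bE\,\delta_N\lesssim\theta^N$.
\end{thm}

\begin{proof}
The first bound follows from Proposition \ref{unif}(i). Put $D=JG-aG_NJ$. For $k\le N$, let
$\Pi_k$ be the operator that averages over the cubes of $\cS_k$, on either space. Applying
Proposition \ref{unif}(i) in each cube gives $\|(1-\Pi_k)G_N\|\lesssim\tau^{-k/2}$, and the
same holds for $G$. Since $J\Pi_k=\Pi_kJ$, we obtain
$\|D-\Pi_kD\Pi_k\|\lesssim\tau^{-k/2}$.

In the orthonormal systems $(m^{k/2}1_S)_{S\in\cS_k}$, the operator $\Pi_kD\Pi_k$ is an
$m^k\times m^k$ matrix. By Lemma \ref{ident}, \eqref{glob} and Theorem \ref{decay}, each
entry has $L^2(\bP)$-norm at most $Cm^k\theta^N$. Hence
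$\bE\|D\|\lesssim\tau^{-k/2}+m^{2k}\theta^N$. We take $k$ to be the integer part of a small
multiple of $N$.
\end{proof}

The remaining arguments are deterministic. We prove each assertion of Theorems \ref{mainhk}
and \ref{mainres} with $h_N=C\delta_N^b$ for some $b\in(0,1]$. The bound on $\bE h_N$ then
follows from Jensen's inequality. We write $\delta=\delta_N$, and fix an integer
$k\in[0,N]$ with $m^k\asymp\delta^{-1/2}$. This is possible because $m\ge L$ and
$\delta\ge L^{-N}$. Thus
\begin{equation}\label{choice}
L^{-\alpha k}+m^k\delta\lesssim\delta^b .
\end{equation}

\section{Estimates for semigroups and heat kernels}\label{hk}

In this section we prove Theorem \ref{mainhk}, starting with the semigroups.

\begin{lem}\label{sg}
For $t>0$ we have $\|JP_{at}-P^N_tJ\|_{L^2(\mu)\to L^2(\mu_N)}\lesssim t^{-1}\delta$.
\end{lem}

\begin{proof}
Let $\gamma_t(s)=e^{-t/s}$ for $s>0$ and $\gamma_t(s)=0$ otherwise. Put $T=a^{-1}G$. Then
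$P_{at}=\Pi_0+\gamma_t(T)$ and $P^N_t=\Pi_0+\gamma_t(G_N)$. Since $\gamma_1'\in H^1(\R)$,
Fourier inversion and scaling give
\[
\gamma_t(s)=\int_\R\frac{e^{irs}-1}{ir}\,g_t(r)\,dr,\qquad\|g_t\|_{L^1}\lesssim t^{-1}.
\]
Duhamel's formula gives $\|Je^{irT}-e^{irG_N}J\|\le|r|\,\|JT-G_NJ\|$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainhk}{\rm(i)}]
Choose $S,S'\in\cS_k$ containing $x$ and $y$. By Lemma \ref{sg}, the averages of
$p(at,\cdot,\cdot)$ and $p_N(t,\cdot,\cdot)$ over $S\times S'$ differ by at most
$Cm^kt^{-1}\delta$. By Proposition \ref{unif}(iii), these averages differ from $p(at,x,y)$
and $p_N(t,x_N,y_N)$ by at most $C(1+t^{-\kappa})L^{-\alpha k}$. Now use \eqref{choice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainhk}{\rm(ii)}]
We may assume that $\delta<1$. Let $b$ be the exponent obtained in (i), and put
$s=\delta^{b/(2\kappa+2)}\ge\tau^{-N}$. Suppose that the processes start from close points.
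By (i), the laws of the level-$N$ cubes containing $X_{as}$ and $X^N_s$ differ in total
variation by at most $Cs^{-\kappa}\delta^b$. Points in a common level-$N$ cube are close. By
the Markov property, we can therefore couple the processes so that $X_{ais}$ and $X^N_{is}$
are close for all integers $0\le i\le1/s$, except with probability $C\delta^{b/2}$. By
Proposition \ref{unif}(iv), neither process moves further than $s^{1/(2d_w)}$ during one of
these time steps, except with probability $Cs^{-1}\exp(-c_0s^{-1/(2d_w)})$. All these errors
are bounded by a multiple of a positive power of $\delta$.
\end{proof}

\section{Estimates for resistances}\label{res}

In this section we prove Theorem \ref{mainres}. We first show that a regular function can be
moved from one space to the other at almost no cost in energy.

\begin{lem}\label{move}
Let $(V',\cE')$ and $(V'',\cE'')$ be $(F,a\cE)$ and $(V_N,\cE_N)$, in either order. Let
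$\zeta$ be in the domain of $\cE'$, with $\|\zeta\|_{C^\alpha}\lesssim1$. Then there is a
continuous $u$ on $V''$ such that $\cE''(u)\le\cE'(\zeta)+C\delta^b$, and
$|u(x)-\zeta(y)|\lesssim\delta^b$ for close points $x$ and $y$.
\end{lem}

\begin{proof}
Let $G'$ and $G''$ be the two Green operators, and let $K$ be $J$ or $J^*$ as appropriate.
Then $\|KG'-G''K\|\lesssim\delta$. We may assume that $\zeta$ has mean zero. For
$\tau^{-N}\le s\lesssim1$, put
\[
v=(1-s\Delta')^{-1}\zeta,\qquad f=(\zeta-v)/s,\qquad u=G''Kf .
\]
Then $v=G'f$, $\|f\|_\infty\lesssim s^{-1}$ and $\|u-Kv\|_{L^2}\lesssim\delta/s$. Using
\eqref{hold} to compare $K^*Kv$ with $v$, we find
\[
\cE''(u)=\la Kf,u\ra=\la f,v\ra+O(s^{-2}\delta^\alpha),\qquad
\la f,v\ra=\cE'(v)\le\cE'(\zeta).
\]
Comparing the averages of $u$ and $v$ over a cube of $\cS_k$, and using \eqref{hold} and
\eqref{smooth}, we obtain
\[
|u(x)-\zeta(y)|\lesssim s^{-1}(L^{-\alpha k}+m^{k}\delta)+s^{\alpha/d_w}.
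\]
By \eqref{choice}, it suffices to take $s$ to be a small positive power of $\delta$.
\end{proof}

\begin{lem}\label{pot}
For all large $N\le\infty$ and each $i$, there is $\zeta\in\cC_N$ with
$\cE_N(\zeta)\le\sigma^{(i)}_N$ and $\|\zeta\|_{C^\alpha}\lesssim1$ which satisfies the
boundary conditions in the definition of $\sigma^{(i)}_N$ up to $O(L^{-\alpha N})$.
\end{lem}

\begin{proof}
Let $i=1$. For $N=\infty$ and in (RD), let $\zeta$ be the limit in the Dirichlet norm of a
minimizing sequence with values in $[0,1]$. In (RW), let $\zeta$ minimize
\[
\cE_N(u)+2\rho^N\sum_{x_1\text{ minimal}}u(x)^2+2\rho^N\sum_{x_1\text{ maximal}}(1-u(x))^2 .
\]
In every case $0\le\zeta\le1$ and $\cE_N(\zeta)\le\sigma^{(1)}_N$.

The level-one star $U$ of the vertex $(1/L,0,\dots,0)$ contains exactly two cubes of
$\cS_1$. Place a scaled copy of $\zeta$ and $\omega$ on the right cube. Extend to the left
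cube by reflection, oddly for $\zeta$ and evenly for $\omega$. In (RW), give conductance $1$
to the edges that cross the mirror. The resulting function is weakly harmonic in $U$ at
level $N+1$. Indeed, even test functions contribute zero by symmetry, and odd ones by the
minimizing property. Proposition \ref{unif}(ii) bounds its $C^\alpha$ norm on $\frac34U$.
This bounds the $C^\alpha$ norm of $\zeta$ on $[0,\frac34)^d$, and oddness gives the
boundary condition there. The same argument applies at the other corners of $F_0$, with
$1-\zeta$ in place of $\zeta$ at those with $x_1=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainres}{\rm(i)}]
Lemma \ref{reg}(i) gives $\sigma^{(i)}_N\lesssim1$, so we may assume that $\delta$ is small.
Apply Lemma \ref{move} to the function of Lemma \ref{pot}. The resulting $u$ satisfies the
boundary conditions up to an error $\eta=C\delta^b$. The truncation of $(u-\eta)/(1-2\eta)$
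to $[0,1]$ satisfies them exactly. Doing this in both directions gives
\[
\sigma^{(i)}_N\le(1-2\eta)^{-2}(a\sigma+\eta),\qquad
a\sigma\le(1-2\eta)^{-2}(\sigma^{(i)}_N+\eta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainres}{\rm(ii)}]
Choose $S,S'\in\cS_k$ containing $x$ and $y$, and put $f=m^k(1_S-1_{S'})$. The numbers
$R(x,y)^{1/2}$ and $\la f,Gf\ra^{1/2}$ are the suprema of $u(x)-u(y)$ and $\la f,u\ra$ over
$\cE(u)\le1$. By \eqref{morrey} they are bounded and differ by $O(\rho^{-k/2})$. The same
holds for $R_N(x_N,y_N)^{1/2}$ and $\la Jf,G_NJf\ra^{1/2}$. Since $J^*Jf=f$, we have
$|\la f,Gf\ra-a\la Jf,G_NJf\ra|\le2m^k\delta$. As $\rho>1$, the total error is
$O(\delta^b)$.
\end{proof}

\section{Examples}\label{ex}

\subsection{The resistances of Barlow and Bass}

Let $R_N$ be the resistance between opposite faces of the pre-carpet $L^NF_N$ with unit
conductivity. In (RD) with $\omega_S=I$ we have $\sigma^{(1)}_N=\rho^N/R_N$. Theorem
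\ref{mainres}(i) gives, for every generalized carpet,
\[
R_N=(a\sigma)^{-1}\rho^N\big(1+O(\theta^N)\big),\qquad R_{N+1}/R_N=\rho+O(\theta^N).
\]
This is a quantitative form of \cite[Theorem 1.4]{CC}. It also shows that ratios of
successive resistances determine $\rho$, and hence the walk dimension, with exponentially
small error.

\subsection{Restoration of isotropy}

Let $d=2$ and $\omega_S=\mathrm{diag}(1,1/r)$ with $r>0$. The constant $a$ in Theorem
\ref{mainres}(i) is the same for both directions. So the horizontal and vertical resistances
studied in \cite{BHHW} satisfy
\[
|R^y_N(r)/R^x_N(r)-1|\le C(r)\,\theta(r)^N,\qquad\theta(r)<1,
\]
on every planar generalized carpet.

\subsection{Random conductances on a planar carpet}

Consider (RW) with $d=2$. The relation of lying in a common level-$N$ cube is a
correspondence between $(F,R)$ and $(V_N,aR_N)$. It supports a coupling of $\mu$ and
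$\mu_N$, and by Theorem \ref{mainres}(ii) its distortion is at most $h_N$. The two spaces
can therefore be embedded in one metric space so that related points are within distance
$h_N$. The Hausdorff distance between the sets and the bounded Lipschitz distance between
the measures are then at most $h_N$. Thus the distance between spaces that is the input of
\cite{Oi} decays exponentially for the carpet.

\appendix
\section{Proof of planar uniqueness}\label{app}

Here we complete the proof of Theorem \ref{rigid} for $d=2$, where $\bG$ does not contain
the diagonal reflection. Recall the class $\mathfrak Q$ from that proof.

\begin{prp}\label{planar}
If $d=2$, then every $\cQ\in\mathfrak Q$ is a multiple of $\cE$.
\end{prp}

The subtraction argument at the end is that of \cite{BBKT}. The idea behind Lemma
\ref{aniso}, that holes reduce a large anisotropy, is from \cite{BHHW}.

Let $\cQ$ be the total mass of $\Theta$, and let $q_\pm$ be the optimal constants in
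$q_-\cE\le\cQ\le q_+\cE$. For $S\in\cS_k$, set $\cQ_k(u\circ\Psi_S)=\rho^{-k}\Theta(u,u)(S)$.
By \eqref{T2}, this defines a form on $\cF$ that does not depend on $S$ and is invariant
under the two coordinate reflections. By \eqref{T3}, $q_-\cE\le\cQ_k\le q_+\cE$. As in
Section \ref{rig}, $\cQ_k$ is a strongly local Dirichlet form. Moreover,
\[
\cQ_k(u)=\rho^j\sum_{S\in\cS_j}\cQ_{k+j}(u\circ\Psi_S).
\]
Let $s^1_k$ and $s^2_k$ be the horizontal and vertical conductances of $\cQ_k$, and let
$s_k^-$ and $s_k^+$ be their minimum and maximum. Recall that $\cF\subseteq C(F)$ by
\eqref{morrey}.

We use two elementary bounds. First, the conductances have unique minimizers
$\zeta^1,\zeta^2$. The pair $(\zeta^1,\zeta^2)$ for $\cQ_{k+j}$ preserves sides and commutes
with coordinate reflections, so it can replace $H$ in Section \ref{transfer}. For a function
$w$ on the vertices of level $j$, put $Iw=\sum_zw(z)\lambda_z\circ H_j$. Let $D_1(S)$ and
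$D_2(S)$ be the largest absolute increments of $w$ along the horizontal and vertical sides of
$S$. The chain rule gives
\begin{equation}\label{interp}
\cQ_k(Iw)\le2\rho^j\sum_{S\in\cS_j}\big(D_1(S)^2s^1_{k+j}+D_2(S)^2s^2_{k+j}\big).
\end{equation}

Second, let $S_1,\dots,S_\ell\in\cS_j$ be consecutive squares in a row. Let $u$ be
continuous on their union, equal to $0$ on its left side and to $1$ on its right side, with
$u_i=u\circ\Psi_{S_i}\in\cF$. Then, for every $k$,
\begin{equation}\label{series}
\sum_i\cQ_k(u_i)\ge s^1_k/\ell ,
\end{equation}
and equality forces the $u_i$ to agree up to constants. Indeed, $W=\sum_iu_i$ satisfies
$W(1,y)-W(0,y)=1$. So $\frac12(W(x,y)-W(1-x,y)+1)$ is admissible for $s^1_k$, and
$s^1_k\le\cQ_k(W)\le\ell\sum_i\cQ_k(u_i)$. The same bound holds for columns, with $s^2_k$.

\begin{lem}\label{comp}
We have $q_+\lesssim\liminf_ks^+_k$ and $\liminf_ks^-_k\lesssim q_-$.
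\end{lem}

\begin{proof}
Apply \eqref{interp} with $k=0$ to the vertex values of $u\in\cF$. The interpolants converge
uniformly to $u$ as $j\to\infty$. By lower semicontinuity,
\begin{equation}\label{lsc}
\cQ(u)\le4\liminf_{j}\,s^+_j\rho^j\sum_{S\in\cS_j}(\osc_Su)^2 .
\end{equation}
By \eqref{morrey} in each square, $\rho^j\sum_S(\osc_Su)^2\lesssim\cE(u)$. This proves the
first claim.

For the second, fix $k$ and put $s=\inf_{i\ge k}s^-_i$. We show that
\begin{equation}\label{oscb}
(\osc_Fu)^2\lesssim\cQ_k(u)/s .
\end{equation}
Let $u$ be non-constant, and put $t_j=(3L\rho^{-j}\cQ_k(u)/s)^{1/2}$. Let $T$ be a rectangle
made of at most $L$ consecutive squares of $\cS_j$, say in a row. We claim that some path in
$F\cap T$ joins the left and right sides of $T$, and that $u$ oscillates by at most $3t_j$
on it.

For $i\in\mathbb Z$, let $g_i$ be the continuous piecewise linear function that is $1$ on
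$[it_j,(i+1)t_j]$, vanishes outside $((i-1)t_j,(i+2)t_j)$, and is linear in between. Let
$O_i$ be the union of the components of $\{g_i(u)>0\}\cap T$ that meet the left side. These
components are relatively open and path connected. So it is enough to show that some $O_i$
meets the right side.

The function $w_i=g_i(u)1_{O_i}$ is continuous. On each square its energy is at most that of
$g_i(u)$. To see this, note that $(g_i(u)-\eta)^+1_{O_i}$ and $(g_i(u)-\eta)^+1_{O_i^c}$
have disjoint compact supports, use regularity and locality, and let $\eta\downarrow0$. The
function $w=\max_iw_i$ equals $1$ on the left side. Since $\sum_i(g_i')^2\le2t_j^{-2}$, the
chain rule gives
\[
\sum_{S\subseteq T}\cQ_{k+j}(w\circ\Psi_S)\le2t_j^{-2}\rho^{-j}\cQ_k(u)<s/L .
\]
By \eqref{series}, $w$ cannot vanish on the whole right side. This proves the claim.

Now choose such a horizontal and a vertical crossing of each $S\in\cS_j$. By planarity they
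meet, at a point $x_S$ say. If $S$ and $S'$ share a side, the lengthwise crossing of
$S\cup S'$ meets a chosen crossing of each. Hence $|u(x_S)-u(x_{S'})|\lesssim t_j$. The
lengthwise crossing of the bottom row of subsquares of $S$ meets the vertical crossings of
$S$ and of those subsquares. The subsquares of $S$ are connected through shared sides. So
the same bound holds for every $S'\in\cS_{j+1}$ contained in $S$. Summing over $j$, which is
possible since $\rho>1$, proves \eqref{oscb}.

Finally, apply \eqref{oscb} to $u\circ\Psi_S$ and sum over $S\in\cS_k$. This gives
\[
\Big(\inf_{i\ge k}s_i^-\Big)\rho^k\sum_{S\in\cS_k}(\osc_Su)^2\lesssim\cQ(u).
\]
We let $k\to\infty$ and use \eqref{lsc} for the form $\cE$.
\end{proof}

\begin{lem}\label{aniso}
There are $\gamma<1$ and constants $C_j$, depending only on $F$ and $j$, such that
$s^+_k\le C\gamma^js^+_{k+j}+C_js^-_{k+j}$ for all $k$ and $j$. The constant $\gamma$ does
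not depend on $j$.
\end{lem}

\begin{proof}
Call a row of the level-$j$ grid \emph{complete} if all its squares belong to $\cS_j$. Let
$m_0$ be the number of complete rows of level one, so that $2\le m_0<L$. There are $m_0^j$
complete rows of level $j$. Put $\gamma=\rho m_0/L$.

We first show that $\gamma<1$. Let $\zeta$ be the horizontal minimizer for $\cE$. Applying
\eqref{series} to the complete rows of level one gives $\sigma=\cE(\zeta)\ge\gamma\sigma$.
Suppose that equality holds. Then $\zeta$ is constant on each square of an incomplete row.
It also increases by $1/L$ along each horizontal side of each square of a complete row. Take
an incomplete row next to a complete one. Their leftmost squares belong to $\cS_1$ and share
a horizontal side, which is a contradiction.

We may assume that $s^1_{k+j}\ge s^2_{k+j}$, the other case being symmetric. Taking $w=x_2$
in \eqref{interp} gives $s^2_k\le C_js^-_{k+j}$. To bound $s^1_k$, we define $w$ on each
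horizontal line of the level-$j$ grid. If the line lies in $F_j$, put $w=x_1$ on it.
Otherwise one of its segments is not a side of any square of $\cS_j$. In that case put $w=0$
to the left of this segment and $w=1$ to its right.

Apart from the top and bottom sides of $F_0$, a line in $F_j$ that first appears at level
$l$ is interior to a complete row of level $l-1$. So there are at most
$2+(L-1)\sum_{l\le j}m_0^{l-1}\lesssim m_0^j$ lines of the first kind. Hence
$\sum_SD_1(S)^2\lesssim(m_0/L)^j$, while $D_2\le1$. Now \eqref{interp} gives the required
bound on $s^1_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{planar}]
Fix $j$, and let $k\to\infty$ along a sequence on which $s^-_{k+j}$ tends to
$\liminf_is^-_i$. Since $s^+_{k+j}\le q_+\sigma$, Lemmas \ref{comp} and \ref{aniso} give
$q_+\le C\gamma^jq_++CC_jq_-$. Taking $j$ large, we find $q_+\le C_*q_-$, where $C_*$
depends only on $F$. For $\eta>0$, the form $\cQ-(q_--\eta)\cE$ also lies in $\mathfrak Q$.
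Applying the bound to it gives $q_+-q_-+\eta\le C_*\eta$. Letting $\eta\downarrow0$, we
conclude that $q_+=q_-$.
\end{proof}

\end{document}
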